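\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\res}{res}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{theorem}{Theorem}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremone}{Theorem 1}
\newtheorem*{theoremtwo}{Theorem 2}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\done}{\hfill$\Box$\medskip}

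\begin{document}
\title[Polynomial invariants over the integers]{Integral Reflection Groups, Polynomial Invariants and Classifying Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a free $\Z$-module of finite rank, $\Z[L]$ the ring of polynomial functions on $L$, and $W\subset GL(L)$ a finite group. We find all pairs $(W,L)$ for which $\Z[L]^W$ is a polynomial ring.

\smallskip\noindent\textbf{Theorem A.} \emph{$\Z[L]^W$ is a polynomial ring if and only if $W$ is the Weyl group, acting on the fundamental group $L$ of a maximal torus, of a direct product of compact connected Lie groups of the following kinds: groups whose commutator subgroup is a product of groups $SU(m)$ and $Sp(m)$; $SO(2n)$; $(Sp(n_1)\times\cdots\times Sp(n_k))/\{\pm1\}$ with some $n_i$ odd; $G_2$, $\Spin(7)$, $\Spin(8)$, $\Spin(9)$.}

\smallskip\noindent Over the $2$-adic integers one has to add $F_4$ and the complex reflection group $G_{24}$. This supplies the missing prime in Notbohm's classification of $p$-adic reflection groups with polynomial invariants. The same list governs a question in topology.

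\smallskip\noindent\textbf{Theorem B.} \emph{Let $G$ be a compact connected Lie group with maximal torus $T$ and Weyl group $W$. Then $H^*(BG;\F_2)$ is a polynomial ring if and only if $H^*(BT;\Z_2)^W$ is one.}
\end{abstract}
\maketitle

\section{\bf Introduction}

Let $\OO$ be $\Z$ or the ring $\Z_2$ of $2$-adic integers. By a \emph{lattice} we mean a pair $(W,L)$, where $L$ is a free $\OO$-module of finite rank and $W\subset GL(L)$ is a finite group. Set $\OO[L]:=\Sym(\Hom(L,\OO))$. This paper answers the following.

\begin{question}
For which lattices is $\OO[L]^W$ a polynomial ring over $\OO$?
\end{question}

With a field in place of $\OO$ the answer is classical.

\begin{theorem}[Shephard--Todd, Chevalley, \cite{ST}, \cite{Ch}]
In characteristic $0$, a finite linear group has polynomial invariants if and only if it is generated by reflections. The product of the degrees of the basic invariants is then the order of the group.
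\end{theorem}

So $(W,L)$ has to be a \emph{reflection lattice}, that is, $W$ has to be generated by reflections. Over $\Z$ these are the \emph{lattices of compact connected Lie groups}: $L=\pi_1(T)$ for a maximal torus $T$, $W$ is the Weyl group, and $\Z[L]=H^*(BT;\Z)$. Generation by reflections is far from sufficient. The main known results are as follows.

\begin{theorem}[M. Demazure, \cite{De}]
The invariants of the lattice of a compact connected Lie group form a polynomial ring once the torsion primes of the group are inverted.
\end{theorem}

\begin{theorem}[D. Notbohm, \cite{No}; see also {\cite[Thm. 12.2]{AGMV}}]
Let $p$ be an odd prime and $(W,L)$ a reflection lattice over $\Z_p$. Then $\Z_p[L]^W$ is a polynomial ring if and only if the coinvariants $L_W$ are torsion free and $\sum_w(1-w)L$ is a direct sum of members of an explicit list.
\end{theorem}

\begin{theorem}[D. Mundelius, \cite{Mu2}]
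Among the $\Z$-lattices in the irreducible reflection representation of $S_n$, $n\ge3$, those with polynomial invariants are the root lattice and, for $n=4$, one further lattice.
\end{theorem}

General criteria over Dedekind domains are given in \cite{Mu1}, and the integral invariants for the spin groups are studied in \cite{BW}. To our knowledge the question has remained open over $\Z_2$, and hence over $\Z$.

The prime $2$ differs from the others because $W$ need not act faithfully on $L/2L$. The reduction of $\OO[L]^W$ is then smaller than the ring of invariants modulo $2$. For $G_2$, for instance, the two rings have generators of degrees $2,6$ and $2,3$. Also, a reflection lattice is in general not a direct sum of irreducible ones, and all the ways of gluing the components have to be taken into account.

Direct sums are defined by $(W_1,L_1)\oplus(W_2,L_2):=(W_1\times W_2,L_1\oplus L_2)$. Consider the following lattices, where the lattice of a Lie group is tensored with $\OO$.
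\begin{enumerate}
\item[(L1)] The \emph{special} lattices (Definition \ref{special}). Over $\Z$ they are the lattices of the groups whose commutator subgroup is a direct product of groups $SU(m)$ and $Sp(m)$.
\item[(L2)] The lattices of $SO(2n)$, $n\ge3$.
\item[(L3)] The lattices $\Lambda(n_1,\dots,n_k)$ of $(Sp(n_1)\times\cdots\times Sp(n_k))/\{\pm1\}$, where at least one $n_i$ is odd.
\item[(L4)] The lattices of $G_2$, $\Spin(7)$, $\Spin(8)$ and $\Spin(9)$.
\item[(L5)] The lattice of $F_4$.
\item[(L6)] For $\OO=\Z_2$ only: the Shephard--Todd group $G_{24}\cong\{\pm1\}\times GL_3(\F_2)$, acting on a stable lattice in $\Q_2^3$. This is the lattice of the Dwyer--Wilkerson space $DI(4)$ \cite{DW}.
\end{enumerate}
Note that $SO(2n+1)$ has the same lattice as $Sp(n)$, and that $SO(4)$ has the lattice $\Lambda(1,1)$. Our main result is the following.

\begin{theorema}
Let $(W,L)$ be a lattice over $\OO$.
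\begin{enumerate}
\item If $\OO=\Z$, then $\Z[L]^W$ is a polynomial ring if and only if $(W,L)$ is a direct sum of lattices from {\rm (L1)--(L4)}.
\item If $\OO=\Z_2$, then $\Z_2[L]^W$ is a polynomial ring if and only if $(W,L)$ is a direct sum of lattices from {\rm (L1)--(L6)}.
\end{enumerate}
\end{theorema}

Set $V:=L/2L$, $N:=\ker(W\to GL(V))$ and $\bar W:=W/N$. For $0\ne\ell\in V^*$ let
\[
U_\ell:=\{v\mapsto v+\ell(v)u \mid u\in\ker\ell\}\subset GL(V).
\]
This is the group of \emph{all} transvections with hyperplane $\ker\ell$, together with the identity. An elementary splitting reduces Theorem A to the cases $N=1$ and $N=\{\pm1\}$. These are settled by two independent theorems. The first is invariant theoretic.

\begin{theoremone}
Let $(W,L)$ be a reflection lattice such that $\OO[L]^W\otimes_\OO\Z_2$ is a polynomial ring.
\begin{enumerate}
\item If $N=1$, then $(W,L)$ is $2$-special (Definition \ref{special}).
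\item If $N=\{\pm1\}$ and $\rank L\ge2$, then $U_\ell\subseteq\bar W$ for some $\ell\neq0$.
\end{enumerate}
\end{theoremone}

The second is group theoretic.

\begin{theoremtwo}
Let $(W,L)$ be a reflection lattice with $N=\{\pm1\}$, $\rank L\ge2$ and $U_\ell\subseteq\bar W$ for some $\ell\ne0$. Then $(W,L)$ is one of {\rm (L4)--(L6)}, or it is a lattice $\Lambda(n_1,\dots,n_k)\neq\Lambda(2)$, with the $n_i$ of any parity.
\end{theoremtwo}

For Theorem 1(2) we show that all invariants of odd degree modulo $2$ are multiples of a single one, and then examine the inertia group of a prime factor of this invariant. For Theorem 2 we lift $U_\ell$ to the group of sign changes in a suitable basis. Either this group is normal in $W$, or the rank is at most $4$. When it is normal, its invariants form a polynomial ring on whose generators the quotient group acts linearly, and Theorem 1(1) can be applied to that action. Such a descent through an inertia subgroup is used over fields by Nakajima \cite{Na} and Braun \cite{Br}.

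Theorem A also determines the split reductive groups over $\Z$ whose adjoint quotient is an affine space over $\Z$ (Corollary \ref{adjoint}).

We next turn to topology. Kono \cite[Thm. 5.2]{Ko} listed the \emph{simple} compact Lie groups $G$ for which $H^*(BG;\F_2)$ is a polynomial ring. Andersen and Grodal \cite[Thm. 1.4]{AG} reduced Steenrod's problem on polynomial cohomology rings over $\F_2$ to the same question for semisimple $G$. They gave an explicit answer when all generators have degree at least $3$, and left open the task of finding a concrete list in general. Theorem 2 applies here as well.

\begin{theoremb}
Let $G$ be a compact connected Lie group with maximal torus $T$ and Weyl group $W$. The following are equivalent:
\begin{enumerate}
\item $H^*(BG;\F_2)$ is a polynomial ring;
\item $H^*(BT;\Z_2)^W$ is a polynomial ring;
\item $G$ is a direct product of groups of the following kinds:
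\begin{enumerate}
\item[(i)] groups whose commutator subgroup is the quotient of a product of groups $SU(m)$ and $Sp(m)$ by a central subgroup of odd order;
\item[(ii)] $SO(m)$, $G_2$, $\Spin(7)$, $\Spin(8)$, $\Spin(9)$, $F_4$;
\item[(iii)] $(Sp(n_1)\times\cdots\times Sp(n_k))/\{\pm1\}$, with some $n_i$ odd.
\end{enumerate}
\end{enumerate}
\end{theoremb}

The resulting list for Steenrod's problem is Corollary \ref{steenrod}. Theorems 1 and A are proved in Section 2, Theorem 2 in Section 3, and Theorem B in Section 4.

\section{\bf Theorem A}

We fix the following notation: $K:=\Frac\OO$, $n:=\rank L$, $X:=\Hom(L,\OO)$, $S:=\OO[L]$, $R:=S^W$. The $r$-th elementary symmetric function is $\sigma_r$, and $\sigma_r(x^2)$ stands for $\sigma_r(x_1^2,x_2^2,\dots)$. The group of signed permutation matrices is $W(B_n)$, and $W(D_n)$ is its usual subgroup of index $2$.

The only roots of unity in $K$ are $\pm1$. So a reflection $s\in W$ has the form
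\[
s(v)=v-\alpha_s(v)a_s,\qquad a_s\in L\text{ primitive},\quad \alpha_s\in X,\quad \alpha_s(a_s)=2,
\]
and $s\in N$ if and only if $\alpha_s\in2X$. For a reflection lattice set $Q:=\sum_s\OO a_s$. If $W=\prod W_j$ is the decomposition into irreducible reflection groups over $K$, then $Q=\bigoplus Q_j$ and $KL=(KL)^W\oplus\bigoplus KQ_j$.

We use the classification of Clark and Ewing \cite{CE}: \emph{an irreducible reflection group over $\Q$ or $\Q_2$ is either a Weyl group in its reflection representation, or it is $G_{24}$ over $\Q_2$.} The degrees of $G_{24}$ are $4,6,14$. The number $3$ is a degree of an irreducible Weyl group only in type $A_m$, $m\ge2$.

\begin{Definition}\label{special}
Suppose each $(W_j,Q_j)$ is isomorphic to one of
\[
\bigl(S_{m+1},\ \{x\in\OO^{m+1}\mid \textstyle\sum x_a=0\}\bigr),\qquad (W(B_m),\OO^m).
\]
We call $(W,L)$ \emph{special} if $L/Q$ is torsion free, and \emph{$2$-special} if $L/Q$ has no $2$-torsion. Over $\Z_2$ the two notions agree.
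\end{Definition}

The first lemma is standard (compare \cite{Mu1}).

\begin{Lemma}\label{basic}\
\begin{enumerate}
\item If $R$ is a polynomial ring, then $W$ is generated by reflections, and $R$ has $n$ homogeneous generators, the product of whose degrees is $|W|$.
\item A direct sum of reflection lattices has polynomial invariants if and only if each summand does.
\item Let $f_1,\dots,f_n\in R$ be homogeneous with $\prod\deg f_i=|W|$. Suppose that $0$ is their only common zero in $L\otimes\bar\F_p$, for each prime $p$ which is not a unit of $\OO$. Then $R=\OO[f_1,\dots,f_n]$.
\end{enumerate}
\end{Lemma}

\pf Set $I(R):=R_+/R_+^2$. If $R$ is a polynomial ring, then $I(R)$ is free of rank $n$, and a homogeneous basis of it lifts to generators of $R$. Now (1) follows from the theorem of Shephard--Todd and Chevalley.

For a reflection lattice, $I(R)\otimes K$ has dimension $n$. So $R$ is a polynomial ring if and only if $I(R)$ is torsion free. Since $I(R_1\otimes R_2)=I(R_1)\oplus I(R_2)$, we get (2).

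In (3), the $f_i$ form a regular sequence modulo each $p$, so $S/(f_1,\dots,f_n)$ vanishes in degrees greater than $\sum(\deg f_i-1)$. Hence $S$ is finite over the normal ring $\OO[f_1,\dots,f_n]$, of rank $\prod\deg f_i=|W|$. This ring therefore has the same fraction field as $R$, and equals $R$.\done

\begin{Lemma}\label{reduction}
Let $p$ be a prime which is not a unit of $\OO$, and suppose $R\otimes_\OO\Z_p$ is a polynomial ring. Set $\bar S:=S/pS$ and $\bar R:=R/pR$. Then $\bar R$ is a polynomial subring of $\bar S^W$ and $[\Frac\bar S:\Frac\bar R]=|W|$. If $W$ acts faithfully on $L/pL$, then $\bar R=\bar S^W$ and $L/Q$ has no $p$-torsion.
\end{Lemma}

\pf We have $R\cap pS=pR$, so $\bar R\subseteq\bar S^W$. As in Lemma \ref{basic}(1), $\bar R$ has $n$ homogeneous generators, the product of whose degrees is $|W|$. Since $\bar S$ is finite over $\bar R$, it has rank $|W|$.

If the action is faithful, then $\bar S^W$ is finite and birational over the normal ring $\bar R$, so the two are equal. In particular each element of $\Hom(L/Q,\F_p)$, being an invariant linear form, lifts to $X^W=\Hom(L/Q,\OO)$. So $L/Q$ has no $p$-torsion.\done

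\begin{Lemma}\label{split}
Every reflection lattice is a direct sum of reflection lattices of the following types:
\begin{enumerate}
\item[(a)] $N=1$;
\item[(b)] $N=\{\pm1\}$ and $n\ge2$;
\item[(c)] $(W(B_n),\OO^n)$ with $n\ge1$, or $(W(D_n),\OO^n)$ with $n\ge3$.
\end{enumerate}
Among these, $N$ contains a reflection only for $(W(B_n),\OO^n)$.
\end{Lemma}

\pf Let $g=1+2h\in N$. Then $g^2\equiv1 \pmod 4$ has finite order, so $g^2=1$ by Minkowski's lemma. Thus $N$ is commutative, and $(1-g)/2=-h$ is an idempotent endomorphism of $L$. Consequently $L=\bigoplus L_\chi$ is the direct sum of the nonzero eigenlattices of $N$, and $W$ permutes them.

Group the $L_\chi$ into $W$-orbits. A reflection acts nontrivially on only one of the resulting summands, so $(W,L)$ splits accordingly. We may therefore assume that there is a single orbit.

If there is only one $L_\chi$, then $N\subseteq\{\pm1\}$, and we are in case (a) or (b), or $n=1$. Otherwise some reflection $s$ moves some $L_\chi$. Then $1-s$ is injective on $L_\chi$, so all the $L_\chi$ have rank $1$. Choose generators $e_1,\dots,e_n$ for them in one $W$-orbit. Then $W\subseteq W(B_n)$.

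The image of $W$ in $S_n$ is transitive and generated by transpositions. Choosing reflections along a spanning tree, and changing the signs of some $e_i$, we may assume $S_n\subseteq W$. As $N\ne1$, there is a reflection in $W$ outside $S_n$, so $W$ is $W(D_n)$ or $W(B_n)$. The group $W(D_2)$ does not occur, since $N$ is not scalar. The last assertion is clear.\done

We now prove Theorem 1.

\begin{Theorem}\label{one}
Let $(W,L)$ be a reflection lattice such that $R\otimes_\OO\Z_2$ is a polynomial ring.
\begin{enumerate}
\item If $N=1$, then $(W,L)$ is $2$-special.
\item If $N=\{\pm1\}$ and $n\ge2$, then $U_\ell\subseteq\bar W$ for some $\ell\ne0$.
\end{enumerate}
\end{Theorem}

\pf We use Lemma \ref{reduction} with $p=2$.

(1) By that lemma $L/Q$ has no $2$-torsion and $\bar R=\bar S^W$. Fix a component $W_j$.

Suppose $W_j=G_{24}$, and let $g\in W_j$ have order $7$. Then $g$ has no nonzero fixed vector in $KQ_j$. So $e:=1-\frac17\sum_{i=0}^6g^i$, which preserves $L$, is the projection onto $KQ_j$. The central involution of $W_j$ is $1-2e$, and lies in $N$. This is a contradiction, so $W_j$ is a Weyl group.

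If $W_j$ has type $A_m$, its reflections are all conjugate. So $Q_j$ is spanned by one orbit of roots, and is as required.

Suppose $W_j$ has another type. We claim that some reflection of $W_j$ acts trivially on $Q_j/2Q_j$. By Lemma \ref{split}, applied to the irreducible lattice $(W_j,Q_j)$, the claim gives $(W_j,Q_j)\cong(W(B_m),\OO^m)$ and finishes the proof of (1).

To prove the claim we may take $\OO=\Z_2$, so that $L=Q\oplus M$ for some submodule $M$. Let $q\neq0$ be a $W$-invariant quadratic form on $KL$ which factors through the projection onto $KQ_j$. Scale it so that $q(Q_j)\subseteq\Z_2$ and $q(Q_j)\not\subseteq2\Z_2$. Set $b(u,v):=q(u+v)-q(u)-q(v)$. Invariance under a reflection $s\in W$ gives
\begin{equation}\label{polar}
b(v,a_s)=\alpha_s(v)\,q(a_s),\qquad v\in KL.
\end{equation}
Hence $b(L,Q)\subseteq\Z_2$, and
\[
\tilde q(u+m):=q(u)+b(u,m),\qquad u\in Q,\ m\in M,
\]
is an integral quadratic form on $L$. The difference $\tilde q-q$ factors through $L/Q$, on which $W$ acts trivially. So $\tilde q\in R$.

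Let $\partial$ be the derivation of $\bar S$ with $\partial x=x^2$ for each linear form $x$ (the first Steenrod operation). It commutes with $GL(V)$ and with restriction to subspaces. Thus $\partial\tilde q\in\bar S^W=\bar R$ lifts to a cubic form $f\in R$. As $W_j$ has no cubic invariants in characteristic $0$, $f$ vanishes on $Q_j$. Hence $\partial$ kills the reduction of $q|_{Q_j}$. Now
\[
\partial\Bigl(\sum_{a\le c}q_{ac}x_ax_c\Bigr)=\sum_{a<c}q_{ac}(x_a^2x_c+x_ax_c^2),
\]
so $b(Q_j,Q_j)\subseteq2\Z_2$. Therefore $q$ is additive on $Q_j$ modulo $2$, and $q(a_s)$ is a unit for some reflection $s\in W_j$. By \eqref{polar}, $\alpha_s(Q_j)\subseteq2\Z_2$. This proves the claim.

(2) Set $C:=\bar S^W=C_{\rm ev}\oplus C_{\rm odd}$, split according to the parity of the degree. Let $\varepsilon$ be the Euler derivation of $\bar S$, which multiplies a homogeneous element by its degree. It is nonzero and $\Frac\bar S$ is separable over $\Frac C$, so $\varepsilon(C)\ne0$. That is, $C_{\rm odd}\ne0$, and hence $\Frac C\neq\Frac C_{\rm ev}$.

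Since $-1\in W$, we have $\bar R\subseteq C_{\rm ev}$. Also
\[
[\Frac C:\Frac\bar R]=|W|/|\bar W|=2 .
\]
So $C_{\rm ev}$ is birational over $\bar R$, whence $C_{\rm ev}=\bar R$ by normality, and $C_{\rm odd}$ is an $\bar R$-module of rank $1$. It is reflexive, being a direct summand of the finite normal extension $C$ of $\bar R$. As $\bar R$ is factorial,
\[
C_{\rm odd}=\bar R\,\theta
\]
for some homogeneous $\theta$ of odd degree.

Let $h\in\bar S$ be a prime factor of $\theta$, and let
\[
H:=\{g\in\bar W\mid g(f)-f\in h\bar S\ \text{ for all } f\in\bar S\}
\]
be its inertia group. The extension $C\subseteq\bar S^H$ is \'etale at the prime $h\bar S\cap\bar S^H$ \cite[Ch. X]{Ra}. The derivation $\bar S^H\to\bar S/h\bar S$ induced by $\varepsilon$ kills $C$, because $\varepsilon(C)\subseteq C_{\rm odd}\subseteq h\bar S$. So this derivation is zero. Since $\varepsilon$ is the identity on linear forms, we conclude:
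\begin{equation}\label{linear}
\text{every $H$-invariant linear form is divisible by $h$.}
\end{equation}

As $n\ge2$, this forces $H\ne1$. Hence $h$ divides a nonzero linear form $g(x)-x$, so $h=\ell$ is itself linear. Each element of $H$ then has the form $v\mapsto v+\ell(v)u$, and $\ell(u)=0$ by invertibility. The vectors $u$ which occur form a subspace $Y\subseteq\ker\ell$. Each linear form vanishing on $Y$ is $H$-invariant, so it lies in $\F_2\ell$ by \eqref{linear}. Thus $Y=\ker\ell$ and $H=U_\ell$.\done

We next compute the invariants of the lattices in the list. Several of these computations are known (see \cite{De}, \cite{BW}, \cite{DW}), but they are short and we include them.

\begin{Proposition}\label{examples}
The lattices {\rm (L1)}, {\rm (L2)} and {\rm (L4)} have polynomial invariants over $\OO$.
\end{Proposition}

\pf In each case we apply Lemma \ref{basic}(3).

\underline{Special lattices.} Fix $j$. Extend the coordinates $x_a$ of $Q_j$ to $KL$, by zero on $(KL)^W$ and on the other components. Since $Q$ is a direct summand of $L$, some $\omega\in X$ agrees with $x_1$ on $Q$. Then $\omega=\omega_0+x_1$, where $\omega_0$ is invariant and vanishes on $Q$.

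If $W_j=S_{m+1}$, the orbit of $\omega$ is $\{\omega_0+x_a\}$, and we take $\sigma_2,\dots,\sigma_{m+1}$ of these forms. If $W_j=W(B_m)$, the orbit is $\{\omega_0\pm x_a\}$, and we take $\sigma_1,\dots,\sigma_m$ of the products $(\omega_0+x_a)(\omega_0-x_a)$. Do this for all $j$, and add a basis of $\Hom(L/Q,\OO)$. We get $n$ invariants, the product of whose degrees is $|W|$. A common zero lies in $Q\otimes\bar\F_p$, and all its coordinates $x_a$ vanish.

\underline{$SO(2n)$.} Take $\sigma_1(x^2),\dots,\sigma_{n-1}(x^2)$ and $x_1\cdots x_n$.

\underline{$G_2$.} Here $W=S_3\times\{\pm1\}$ acts on $\{x\in\OO^3\mid\sum x_a=0\}$. Take $\sigma_2(x)$ and $\sigma_3(x)^2$.

\underline{$\Spin(8)$.} Here $W=W(D_4)$ and $L=\{x\in\OO^4\mid\sum x_a\in2\OO\}$. So $X$ is spanned by the $x_a$ and $y:=\frac12\sum x_a$. Let $e_+$ (respectively $e_-$) be the product of the four forms $\frac12(x_1\pm x_2\pm x_3\pm x_4)\in X$ with an even (respectively odd) number of minus signs. Expanding,
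\begin{equation}\label{euler}
16\,e_\pm=\sigma_1(x^2)^2-4\sigma_2(x^2)\pm8x_1x_2x_3x_4 .
\end{equation}
Set $q:=\frac12\sigma_1(x^2)=2y^2-\sigma_2(x)$ and $r:=\sigma_3(x^2)$. Then $q,e_+,e_-,r\in R$, and $2\cdot4\cdot4\cdot6=192=|W|$.

Consider a common zero. There $x_1x_2x_3x_4=e_+-e_-=0$. If $p\ne2$, then \eqref{euler} shows that all $\sigma_i(x^2)$ vanish, so the point is $0$. If $p=2$, then $\sigma_1(x)=2y=0$, $\sigma_2(x)=q=0$ and $\sigma_3(x)^2=r=0$. So all $x_a$ vanish. Then $y^4=e_+=0$, and again the point is $0$.

\underline{$\Spin(9)$.} The module $L$ is the same, and $W=W(B_4)$. A sign change fixes $q$ and $r$ and interchanges $e_+$ and $e_-$. Take $q$, $r$, $e_++e_-$ and $e_+e_-$.

\underline{$\Spin(7)$.} Here $W=W(B_3)$ acts on the direct summand $x_4=0$ of the preceding module, where $e_+=e_-$. Take the restrictions of $q$, $e_+$ and $r$.\done

The lattice $\Lambda(n_1,\dots,n_k)$, with $n=\sum n_i$, is given explicitly by
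\[
W=W(B_{n_1})\times\cdots\times W(B_{n_k}),\qquad L=\Lambda_n:=\OO^n+\OO\,(\tfrac12,\dots,\tfrac12).
\]

\begin{Proposition}\label{quaternionic}
Let $(W,L)=\Lambda(n_1,\dots,n_k)$. If some $n_i$ is odd, then $R$ is a polynomial ring. If all $n_i$ are even and $n\ge3$, then $R\otimes_\OO\Z_2$ is not a polynomial ring.
\end{Proposition}

\pf Let $\Delta\lhd W$ be the group of all $2^n$ sign changes. A basis of $X$ is given by $z:=2x_1$ and $y_i:=x_i-x_1$, $i\ge2$. Set $u_i:=x_i^2$. The $\Delta$-invariants
\[
4u_1=z^2,\qquad u_i-u_1=y_i(y_i+z)\quad(i\ge2)
\]
satisfy Lemma \ref{basic}(3). Hence $S^\Delta=\Sym(X')$, where $X':=\{\sum c_iu_i\mid c_i\in\OO,\ \sum c_i\in4\OO\}$.

The group $\Sigma:=W/\Delta=\prod S_{n_i}$ acts linearly on $X'$, by permuting the $u_i$. So after halving degrees,
\[
R=\OO[L']^\Sigma,\qquad L':=\Hom(X',\OO)=\OO^n+\OO\,(\tfrac14,\dots,\tfrac14).
\]
If $n\le2$ and some $n_i$ is odd, then $\Sigma=1$ and we are done. Assume $n\ge3$. The differences of standard basis vectors are then primitive in $L'$. So the module $Q'$ attached to $(\Sigma,L')$ consists of the vectors of $\OO^n$ whose coordinates sum to zero in each of the $k$ blocks.

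Suppose $n_i$ is odd, and let $v=c+j(\frac14,\dots,\frac14)$, with $c\in\OO^n$ and $j\in\OO$, have all block sums zero. Then $jn_i\in4\OO$, so $j\in4\OO$ and $v\in Q'$. Thus $(\Sigma,L')$ is special, and Proposition \ref{examples} applies.

Suppose all $n_i$ are even. A vector with coordinates $\pm\frac12$ and all block sums zero gives an element of order $2$ in $L'/Q'$. On the other hand $\Sigma$ acts faithfully on $X'/2X'$. Indeed, a permutation which fixes every $u_i-u_j$ modulo $2$ preserves every pair $\{i,j\}$, and $n\ge3$. By Theorem \ref{one}(1), $R\otimes_\OO\Z_2$ is not a polynomial ring.\done

\begin{Proposition}\label{exceptional}
The lattices {\rm (L5)} and {\rm (L6)} have polynomial invariants over $\Z_2$. The lattice {\rm (L5)} does not have polynomial invariants over $\Z$.
\end{Proposition}

\pf \underline{$G_{24}$.} $N$ is a normal $2$-subgroup containing $-1$. So $N=\{\pm1\}$ and $\bar W=GL_3(\F_2)$. By Dickson's theorem $\bar S^W=\F_2[c_4,c_6,c_7]$, with $\deg c_i=i$. As $R$ lives in even degrees, $R/2R\subseteq\F_2[c_4,c_6,c_7^2]$. Both rings have the Hilbert series of a polynomial ring with degrees $4,6,14$, so they are equal. Hence $R$ is generated by three elements.

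\underline{$F_4$ over $\Z_2$.} We may take for $L$ the module used for $\Spin(8)$. Then $\Gamma:=W/W(D_4)\cong S_3$ acts on $R':=S^{W(D_4)}=\Z_2[q,e_+,e_-,r]$, fixing $q$. It is generated by an element $\tau$ of order $3$ and the class $\gamma$ of a sign change. Set $\pi:=\frac13(1+\tau+\tau^2)$.

The $\gamma$-invariants in $R'_4$ have rank $2$, while the $W$-invariants have rank $1$, the degrees of $F_4$ being $2,6,8,12$. So $\tau$ acts nontrivially on $R'_4$. It follows that $R'_4=\Z_2q^2\oplus M$, where $M:=\ker(\pi|_{R'_4})$ has rank $2$. Also $\tau$ acts trivially on the rank one module $(R'_+/R'^2_+)_6$. So the $\Gamma$-invariant $\pi(r)$ can replace $r$ as a generator, and
\[
R'=\Z_2[q,\pi(r)]\otimes\Sym(M).
\]
The module $M/2M$ is irreducible, so all $\Gamma$-stable lattices in $\Q_2M$ are homothetic. Hence the dual of $M$ is the special lattice of type $A_2$. By Proposition \ref{examples}, $R=R'^\Gamma$ is a polynomial ring.

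\underline{$F_4$ over $\Z$.} $W$ acts faithfully modulo $3$. If $R$ were a polynomial ring, Lemma \ref{reduction} would show that each quartic invariant modulo $3$ is a multiple of $q^2$. But the equivariant derivation with $x\mapsto x^3$ on linear forms sends $q$ to $\sum x_a^4$, which is not such a multiple.\done

\begin{Proposition}\label{local}
Let $(W,L)$ be a reflection lattice over $\OO$. Then $R\otimes_\OO\Z_2$ is a polynomial ring if and only if $(W,L)$ is a direct sum of $2$-special lattices and lattices from {\rm (L2)--(L6)}.
\end{Proposition}

\pf Invariants commute with the flat extension $\OO\subseteq\Z_2$, and a $2$-special lattice becomes special over $\Z_2$. So the condition is sufficient, by Lemma \ref{basic}(2) and Propositions \ref{examples}, \ref{quaternionic} and \ref{exceptional}.

For the converse we may assume, by Lemmas \ref{basic}(2) and \ref{split}, that $(W,L)$ has type (a), (b) or (c). In type (c) it is special or belongs to (L2). In type (a) it is $2$-special, by Theorem \ref{one}(1).

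In type (b) we apply Theorem \ref{one}(2) and then Theorem 2, which is proved in Section 3. So $(W,L)$ belongs to (L4)--(L6), or is $\Lambda(n_1,\dots,n_k)\ne\Lambda(2)$. In the last case some $n_i$ is odd, by Proposition \ref{quaternionic}.\done

\noindent\underline{The proof of Theorem A}

By Lemma \ref{basic}(1) only reflection lattices need be considered. Item (2) is Proposition \ref{local} with $\OO=\Z_2$.

Let $\OO=\Z$. Direct sums of lattices from (L1)--(L4) have polynomial invariants, by Propositions \ref{examples} and \ref{quaternionic}. Conversely, suppose $R$ is a polynomial ring. Decompose $(W,L)$ as in Proposition \ref{local}. Each summand has polynomial invariants over $\Z$, so (L5) does not occur, by Proposition \ref{exceptional}. By Minkowski's lemma a finite group acts faithfully modulo every odd prime. So Lemma \ref{reduction} shows that each $2$-special summand is special.\done

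\begin{Corollary}\label{adjoint}
Let $\mathbf G$ be a split reductive group over $\Z$, with Lie algebra $\mathfrak g$, Weyl group $W$ and cocharacter lattice $L$. Then $\Z[\mathfrak g]^{\mathbf G}$ is a polynomial ring if and only if $(W,L)$ is a direct sum of lattices from {\rm (L1)--(L4)}.
\end{Corollary}

\pf It suffices to show that the restriction $\Z[\mathfrak g]^{\mathbf G}\to\Z[L]^W$ is bijective. It is injective, as it is so over $\Q$. By Lemma \ref{split} we may check surjectivity when the lattice has type (a), (b) or (c).

If no root vanishes modulo a prime, surjectivity is the Chevalley isomorphism of Bouthier and \v Cesnavi\v cius \cite{BC}. Otherwise some root lies in $2X$, so $N$ contains a reflection and $\mathbf G=Sp_{2n}$. In this case the coefficients of the characteristic polynomial restrict to the generators $\pm\sigma_i(x^2)$.\done

\section{\bf Theorem 2}

This section is devoted to the following result, which is Theorem 2.

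\begin{Theorem}\label{two}
Let $(W,L)$ be a reflection lattice with $N=\{\pm1\}$, $n\ge2$ and $U_\ell\subseteq\bar W$ for some $\ell\neq0$. Then $(W,L)$ is one of {\rm (L4)--(L6)}, or it is $\Lambda(n_1,\dots,n_k)\ne\Lambda(2)$.
\end{Theorem}

We keep these hypotheses throughout the section. Note that $W$ is not of type $B_2$, since $GL_2(\F_2)$ has no subgroup of order $4$. Let $\Delta\subseteq W$ be the preimage of $U_\ell$. It has order $2^n$.

\begin{Lemma}\label{frame}
There is a basis $e_1,\dots,e_n$ of $KL$, with coordinates $x_1,\dots,x_n$, such that:
\begin{enumerate}
\item $\Delta$ is the group of all sign changes;
\item $L=\Lambda_n$;
\item each $\alpha_i:=2x_i\in X$ reduces to $\ell$ modulo $2$.
\end{enumerate}
\end{Lemma}

\pf Each $g\in\Delta$ has $g^2\in N=\{\pm1\}$. Suppose $g^2=-1$. Then $L$ is a free $\OO[\sqrt{-1}]$-module, so $g-1$ has rank $n/2$ on $V$. As $g$ acts on $V$ as an element of $U_\ell$, we get $n=2$. But a reflection group over $K$ of rank at most $2$ with an element of order $4$ has type $B_2$, which was excluded.

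So $\Delta$ has exponent $2$, and is diagonalizable over $K$. Having order $2^n$, it consists of all sign changes in a basis $e_1,\dots,e_n$. We take the $e_i$ primitive in $L$. The $i$-th sign change is $s_i(v)=v-\alpha_i(v)e_i$, so $\alpha_i\in X$.

Since $n\ge2$, $s_i\notin N$. So $s_i$ induces a nontrivial element of $U_\ell$, and $\alpha_i$ reduces to $\ell$. Thus for $v\in L$ the numbers $2x_i(v)$ lie in $\OO$ and all have the same parity, which is odd for some $v$. As $\OO^n\subseteq L$, this gives $L=\Lambda_n$.\done

There are now two possibilities:
\begin{enumerate}
\item[(i)] $\ell(a_s)=0$ for every reflection $s\in W$;
\item[(ii)] $\ell(a_s)=1$ for some reflection $s\in W$.
\end{enumerate}

\noindent\underline{The proof of Theorem 2 in case (i)}

Here $W$ fixes $\ell$. So it normalizes $U_\ell$ and $\Delta$, and permutes the submodules $\OO e_i$. Multiplying the $e_i$ by units does not affect Lemma \ref{frame}. We may therefore assume that $e_i$ and $e_j$ lie in the same $W$-orbit whenever $\OO e_i$ and $\OO e_j$ do. Then $\Delta\subseteq W\subseteq W(B_n)$.

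The group $W/\Delta\subseteq S_n$ is generated by transpositions, so after reordering it is $\prod S_{n_i}$. Hence $(W,L)=\Lambda(n_1,\dots,n_k)$. It is not $\Lambda(2)$, because $W$ is not of type $B_2$.\done

\begin{Lemma}\label{rank}
In case {\rm (ii)} we have $n\le4$, $W$ is irreducible, and $L=Q$.
\end{Lemma}

\pf Let $s$ be as in (ii), and write $a:=a_s$, $\alpha:=\alpha_s$. By Lemma \ref{frame}(3), $\alpha_i(a)$ is odd for every $i$. So all coordinates of $a$ are nonzero, and $s$ neither equals nor commutes with $s_i$.

Thus $\langle s,s_i\rangle$ is an irreducible reflection group of rank $2$ over $K$, so its type is $A_2$, $B_2$ or $G_2$. Hence
\[
c_i:=\alpha_i(a)\,\alpha(e_i)\in\{1,2,3\}.
\]
On the other hand $\sum_i\alpha_i(a)e_i=2a$, so
\[
c_1+\cdots+c_n=\alpha(2a)=4 .
\]
Therefore $n\le4$.

A nonzero $W$-stable subspace of $KL$ is $\Delta$-stable, so it is spanned by some of the $e_i$. It contains $a$, because $\alpha(e_i)\ne0$ for all $i$. So it is $KL$, and $W$ is irreducible.

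The only nonzero linear form on $V$ fixed by $U_\ell$ is $\ell$. But $\ell\circ s=\ell+\alpha\ne\ell$ on $V$, since $s\notin N$. So $V$ has no nonzero $W$-invariant linear form, and $L=Q+2L$. Finally $-1\in W$ acts trivially on $L/Q$, so $2L\subseteq Q$ and $L=Q$.\done

\noindent\underline{The proof of Theorem 2 in case (ii)}

By Lemma \ref{rank}, $W$ is irreducible of rank $2$, $3$ or $4$. It contains $-1$ and is not of type $B_2$. So it is $G_{24}$, which is (L6), or it has type $G_2$, $B_3$, $B_4$, $D_4$ or $F_4$. It remains to identify $L=Q$ for these five types.

In type $D_4$ all reflections are conjugate. So $L$ is the root lattice, and we get the lattice of $\Spin(8)$.

In the other types there are two classes of reflections. Let $M_1$ and $M_2$ be the $\OO$-spans of the short and of the long roots. Then $M_1\supseteq M_2\supseteq dM_1$, with $d=3$ for $G_2$ and $d=2$ otherwise. Up to a scalar, $L=\lambda M_1+\mu M_2$ with $\lambda,\mu\in\OO$ generating the unit ideal. This module is $M_2$ if $\lambda\in d\OO$, and $M_1$ if not.

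In types $G_2$ and $F_4$ the pairs $(W,M_1)$ and $(W,M_2)$ are isomorphic, the root systems being self-dual. Both are the lattice of the corresponding Lie group. In type $B_n$ the module $M_1=\OO^n$ is excluded, as $N$ would contain all sign changes. The module $M_2=\{x\in\OO^n\mid\sum x_a\in2\OO\}$ gives the lattice of $\Spin(2n+1)$, $n=3,4$.\done

\section{\bf Classifying spaces with polynomial cohomology}

In this section $G$ is a compact connected Lie group with maximal torus $T$ and lattice $(W,L)$ over $\Z$. Cohomology has coefficients in $\F_2$. We identify $V$ with the group of elements of order at most $2$ in $T$. Two classical theorems will be needed.

\begin{Theorem}[A. Borel, \cite{Bo2}]\label{borel}
The following are equivalent: $H^*(G;\Z)$ has no $2$-torsion; each elementary abelian $2$-subgroup of $G$ lies in a torus; $G$ is of kind {\rm (i)} in Theorem B. In this case $H^*(BG)$ is a polynomial ring whose degrees are twice the degrees of $W$.
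\end{Theorem}

\begin{Theorem}[D. Quillen, \cite{Q1}]\label{quillen}
Let $E$ range over the elementary abelian $2$-subgroups of $G$, with morphisms given by conjugation in $G$.
\begin{enumerate}
\item Each $H^*(BE)$ is a finite $H^*(BG)$-module.
\item The kernel of $H^*(BG)\to\varprojlim H^*(BE)$ consists of nilpotent elements, and each element of the limit has a $2^r$-th power in the image, for some $r$.
\item The minimal primes of $H^*(BG)$ correspond bijectively to the conjugacy classes of maximal $E$.
\end{enumerate}
\end{Theorem}

The next proposition is the topological counterpart of Theorem 1.

\begin{Proposition}\label{topone}
Suppose $H^*(BG)$ is a polynomial ring and $(W,L)$ has type {\rm (a)} or {\rm (b)} in Lemma \ref{split}. Then one of the following holds:
\begin{enumerate}
\item $G$ is of kind {\rm (i)};
\item $(W,L)$ has type {\rm (b)}, $U_\ell\subseteq\bar W$ for some $\ell\ne0$, and the maximal elementary abelian $2$-subgroups of $G$ are all conjugate and have rank $n+1$.
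\end{enumerate}
\end{Proposition}

\pf Let $E\supseteq V$ be a maximal elementary abelian $2$-subgroup. By Theorem \ref{quillen}(3), every elementary abelian $2$-subgroup is conjugate into $E$. If $E=V$, then (1) holds by Theorem \ref{borel}. Assume $E\ne V$.

Since $N$ contains no reflection, no root of $G$ is trivial on $V$. So the centralizer $Z_G(V)$ has identity component $T$ and component group $N$. As $E\subseteq Z_G(V)$ and $E\cap T=V$, we are in type (b), and $E=V\times\langle c\rangle$, where $c$ acts on $T$ by inversion. Let $\lambda\in E^*=H^1(BE)$ be the form with kernel $V$, and set $W_E:=N_G(E)/Z_G(E)\subseteq GL(E)$.

If $t\in T$ and $t^4=1$, then $t$ centralizes $V$ and $tct^{-1}=t^2c$. Every element of $V$ is such a square $t^2$. Hence $W_E$ contains the full transvection group $U_\lambda\subset GL(E)$.

We claim that $W_E$ does not fix $\lambda$. Suppose it does. Let $\delta\in H^*(BE)$ be the product of all nonzero elements of $E^*$. Both $\delta$ and $\delta\lambda$ are $W_E$-invariant and restrict to zero on proper subgroups of $E$. So they define elements of the limit in Theorem \ref{quillen}(2). For large $r$, therefore, $\delta^{2^r}$ and $(\delta\lambda)^{2^r}$ lie in the image of $\res:H^*(BG)\to H^*(BE)$.

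The kernel of $\res$ consists of nilpotent elements, so it is zero, and the image is a normal ring. The class $\lambda^{2^r}$ lies in the fraction field of the image and is integral over the image. Hence $\lambda^{2^r}=\res(u)$ for some $u\in H^*(BG)$. This class $u$ is nonzero on $\langle c\rangle$ and zero on $V$. But $G$ is connected, so $c$ is conjugate to an element of $V$. This contradiction proves the claim.

Consequently $U_\mu\subseteq W_E$ for some $\mu\in E^*$, $\mu\ne0,\lambda$. Set $\ell:=\mu|_V\ne0$. The maps $e\mapsto e+\mu(e)v$, with $v\in\ker\ell$, belong to $U_\mu$, preserve $V$, and induce $U_\ell$ on it. An element of $G$ which normalizes $V$ also normalizes $T$, the identity component of $Z_G(V)$. Hence $U_\ell\subseteq\bar W$.\done

For $k=1$, the first assertion below is Kono's theorem on $PSp(2m+1)$ \cite{Ko}.

\begin{Proposition}\label{topsp}
Let $P:=\prod_{i=1}^k Sp(n_i)$, $n:=\sum n_i$ and $G:=P/\{\pm1\}$.
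\begin{enumerate}
\item If $n_1$ is odd, then $H^*(BG)$ is a polynomial ring. Its degrees are $2,3$, together with $8,12,\dots,4n_1$, and with $4,8,\dots,4n_i$ for each $i\ge2$.
\item If all $n_i$ are even, then $G$ does not satisfy Proposition \ref{topone}(2).
\end{enumerate}
\end{Proposition}

\pf (1) Set $\tilde G:=(Sp(1)\times P)/\{\pm1\}$. There are fibrations
\[
BP\to B\tilde G\to BSO(3),\qquad BSp(1)\to B\tilde G\to BG .
\]
Let $\rho_i$ be the real representation $(h,g)\cdot v=g_ivh^{-1}$ of $\tilde G$ on $\mathbb H^{n_i}$. The Stiefel--Whitney classes $w_{4r}(\rho_i)$, $1\le r\le n_i$, restrict to polynomial generators of $H^*(BP)$. By the Leray--Hirsch theorem, $H^*(B\tilde G)$ is a polynomial ring on these classes and on $w_2,w_3\in H^*(BSO(3))$.

On $Sp(1)$, $\rho_1$ is the sum of $n_1$ copies of $\mathbb H$. As $n_1$ is odd, $w_4(\rho_1)$ restricts to the generator of $H^*(BSp(1))$. By Leray--Hirsch again, $H^*(B\tilde G)=H^*(BG)[w_4(\rho_1)]$ is a polynomial extension. So $H^*(BG)\cong H^*(B\tilde G)/(w_4(\rho_1))$, which gives (1).

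(2) Commutators in $P$ define an alternating form on each elementary abelian $2$-subgroup of $G$, compatibly with conjugation. The diagonal matrices with entries $\pm1$, together with the quaternion scalars $\mathbf i$ and $\mathbf j$, generate an elementary abelian subgroup $E_0\subset G$ of rank $n+1$. On it the form has rank $2$. If Proposition \ref{topone}(2) held, every elementary abelian $2$-subgroup would be conjugate into $E_0$.

Now embed $Sp(2)$ diagonally in $Sp(2)^{n/2}\subseteq P$. The elements
\[
\mathbf i,\quad \mathbf j,\quad \begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \begin{pmatrix}0&1\\1&0\end{pmatrix}
\]
of $Sp(2)$ generate an elementary abelian subgroup of $G$ on which the form has rank $4$. This subgroup is not conjugate into $E_0$.\done

\noindent\underline{The proof of Theorem B}

Assume (3). Groups of kind (i) have $2$-special lattices. Those of kinds (ii) and (iii) have lattices in (L1)--(L5). So (2) holds by Proposition \ref{local}. Condition (1) holds for kind (i) by Theorem \ref{borel}, for kind (ii) by the computations of Borel \cite{Bo1} and Quillen \cite{Q2}, and for kind (iii) by Proposition \ref{topsp}(1). It then holds for $G$, by the K\"unneth formula.

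Conversely, assume (1) or (2). A direct sum decomposition of $(W,L)$ splits the root datum, and hence $G$, into a direct product. Each factor inherits (2) by Lemma \ref{basic}(2). It also inherits (1), since Krull dimension and embedding dimension are both additive under tensor products. So we may assume that $(W,L)$ has one of the types of Lemma \ref{split}.

In type (c), $G$ is $Sp(n)$, $SO(2n+1)$ or $SO(2n)$, and (3) holds. In types (a) and (b), $N$ contains no reflection, so the coroots of $G$ are the vectors $\pm a_s$. Thus $G$ is determined by its lattice, and $\pi_1(G)=L/Q$. In particular $G$ is of kind (i) if its lattice is $2$-special.

If (2) holds, then (3) now follows from Proposition \ref{local}. Suppose (1) holds and $G$ is not of kind (i). By Proposition \ref{topone} and Theorem \ref{two}, $G$ is one of $G_2$, $\Spin(7)$, $\Spin(8)$, $\Spin(9)$, $F_4$, or $G=(\prod Sp(n_i))/\{\pm1\}$. In the last case some $n_i$ is odd, by Proposition \ref{topsp}(2).\done

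We close with the explicit form of Steenrod's problem over $\F_2$.

\begin{Corollary}\label{steenrod}
A graded polynomial ring over $\F_2$, on finitely many generators of positive degree, is the cohomology ring of a space if and only if its multiset of degrees is a disjoint union of copies of the following:
\begin{gather*}
\{1\},\quad\{2\},\quad\{4,6,\dots,2m\},\quad\{4,8,\dots,4m\},\quad\{2,3,\dots,m\},\\
\{2,3,8,12,\dots,4m\}\ \ (m\ge3\text{ odd}),\\
\{4,6,7\},\quad\{4,6,7,8\},\quad\{4,6,7,8,8\},\quad\{4,6,7,8,16\},\\
\{4,6,7,16,24\},\quad\{8,12,14,15\}.
\end{gather*}
\end{Corollary}

\pf These multisets are realized, in order, by $\mathbb RP^\infty$, $\mathbb CP^\infty$, and the classifying spaces of $SU(m)$, $Sp(m)$, $SO(m)$, $PSp(m)$, $G_2$, $\Spin(7)$, $\Spin(8)$, $\Spin(9)$, $F_4$ and $DI(4)$.

Conversely, by \cite[Thm. 1.4]{AG} a polynomial cohomology ring is a tensor product of $H^*(BG)$, for some compact connected Lie group $G$, with copies of $H^*(BDI(4))$, $H^*(\mathbb RP^\infty)$ and $H^*(\mathbb CP^\infty)$. Then $H^*(BG)$ is a polynomial ring, so $G$ is as in Theorem B(3). The degrees of its factors of kinds (i) and (iii) are given by Theorem \ref{borel} and Proposition \ref{topsp}(1), and are unions of multisets in the list.\done

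\begin{thebibliography}{AGMV}
\bibitem[AG]{AG} K. K. S. Andersen, J. Grodal, \emph{The classification of $2$-compact groups}, J. Amer. Math. Soc. 22 (2009), 387--436.
\bibitem[AGMV]{AGMV} K. K. S. Andersen, J. Grodal, J. M. M{\o}ller, A. Viruel, \emph{The classification of $p$-compact groups for $p$ odd}, Ann. of Math. 167 (2008), 95--210.
\bibitem[BW]{BW} D. J. Benson, J. A. Wood, \emph{Integral invariants and cohomology of $B\Spin(n)$}, Topology 34 (1995), 13--28.
\bibitem[Bo1]{Bo1} A. Borel, \emph{Sur l'homologie et la cohomologie des groupes de Lie compacts connexes}, Amer. J. Math. 76 (1954), 273--342.
\bibitem[Bo2]{Bo2} A. Borel, \emph{Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes}, T\^ohoku Math. J. 13 (1961), 216--240.
\bibitem[BC]{BC} A. Bouthier, K. \v Cesnavi\v cius, \emph{Torsors on loop groups and the Hitchin fibration}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022); arXiv:1908.07480.
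\bibitem[Br]{Br} A. Braun, \emph{Finite groups, smooth invariants and isolated quotient singularities}, arXiv:2308.15593.
\bibitem[Ch]{Ch} C. Chevalley, \emph{Invariants of finite groups generated by reflections}, Amer. J. Math. 77 (1955), 778--782.
\bibitem[CE]{CE} A. Clark, J. Ewing, \emph{The realization of polynomial algebras as cohomology rings}, Pacific J. Math. 50 (1974), 425--434.
\bibitem[De]{De} M. Demazure, \emph{Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. 21 (1973), 287--301.
\bibitem[DW]{DW} W. G. Dwyer, C. W. Wilkerson, \emph{A new finite loop space at the prime two}, J. Amer. Math. Soc. 6 (1993), 37--64.
\bibitem[Ko]{Ko} A. Kono, \emph{On cohomology mod $2$ of the classifying spaces of non-simply connected classical Lie groups}, J. Math. Soc. Japan 27 (1975), 281--288.
\bibitem[Mu1]{Mu1} D. Mundelius, \emph{Arithmetic invariants of pseudoreflection groups and regular graded algebras}, J. Algebra 595 (2022), 244--259.
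\bibitem[Mu2]{Mu2} D. Mundelius, \emph{Arithmetic invariant rings of some irreducible complex reflection groups}, arXiv:2303.08497.
\bibitem[Na]{Na} H. Nakajima, \emph{Regular rings of invariants of unipotent groups}, J. Algebra 85 (1983), 253--286.
\bibitem[No]{No} D. Notbohm, \emph{For which pseudo-reflection groups are the $p$-adic polynomial invariants again a polynomial algebra?}, J. Algebra 214 (1999), 553--570.
\bibitem[Q1]{Q1} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. 94 (1971), 549--602.
\bibitem[Q2]{Q2} D. Quillen, \emph{The mod $2$ cohomology rings of extra-special $2$-groups and the spinor groups}, Math. Ann. 194 (1971), 197--212.
\bibitem[Ra]{Ra} M. Raynaud, \emph{Anneaux locaux hens\'eliens}, Lecture Notes in Math. 169, Springer, 1970.
\bibitem[ST]{ST} G. C. Shephard, J. A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. 6 (1954), 274--304.
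\end{thebibliography}
\end{document}
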